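\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{enumitem,xspace}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CONGEST}{$\mathsf{CONGEST}$\xspace}
\newcommand{\LOCAL}{$\mathsf{LOCAL}$\xspace}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Xh}{X_{\mathrm{high}}}
\newcommand{\Xl}{X_{\mathrm{low}}}

\title{Distributed Constant-Distance Ruling Sets\\
with Small Messages in $\poly(\log\log n)$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized distributed algorithm that computes a $5$-ruling set of any $n$-node graph in $\poly(\log\log n)$ rounds, using messages of $O(\log n)$ bits. A $\beta$-ruling set is an independent set that has a member within distance $\beta$ of every node. The running time is optimal up to a polynomial, since every constant $\beta$ requires $\Omega(\log\log n/\log\log\log n)$ rounds [Balliu, Brandt, Kuhn, and Olivetti STOC'22].

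This improves exponentially on the published algorithms for constant $\beta$ in general graphs, which take about $\log^{1/\beta} n$ rounds even with unbounded messages [Bisht, Kothapalli, and Pemmaraju PODC'14; Ghaffari SODA'16]. A running time of $\poly(\log\log n)$ was known for $\beta=O(\log\log n)$ [Gfeller and Vicari PODC'07], and for special families such as graphs of bounded arboricity [Kothapalli and Pemmaraju FSTTCS'12].

The main step takes only $O(\log\log\Delta)$ rounds, where $\Delta$ is the maximum degree. It finds a set that induces a subgraph of polylogarithmic degree and is within distance $5$ of every node. We handle the bandwidth limit by a dichotomy. A high-degree node is either covered by a sparse random sample, or its surroundings are so dense that short detours can carry messages of polynomial size.
\end{abstract}

\section{Introduction}

A \emph{$\beta$-ruling set} of a graph is an independent set $I$ such that every node is within distance $\beta$ of $I$. Awerbuch, Goldberg, Luby, and Plotkin \cite{AGLP89} introduced ruling sets as a way to select well-spread centers. They are now a standard subroutine in distributed algorithms for network decomposition, coloring, and the Lov\'asz Local Lemma. The case $\beta=1$ is the maximal independent set (MIS) problem. It can be solved in $O(\log n)$ randomized rounds of the \CONGEST model, in which a message has $O(\log n)$ bits \cite{Lub86,ABI86}. Khoury and Schild \cite{KS26}, improving on the bound of Kuhn, Moscibroda, and Wattenhofer \cite{KMW16}, recently showed that MIS needs $\Omega(\log n/\log\log n)$ rounds. Their bound also holds in the \LOCAL model, in which messages may be arbitrarily long.

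A much faster algorithm must therefore allow a larger $\beta$. The sparsification of Gfeller and Vicari \cite{GV07}, combined with the algorithm of Schneider, Elkin, and Wattenhofer \cite{SEW13}, gives an $O(\log\log n)$-ruling set in $O(\log\log n)$ randomized rounds. Ghaffari and Grunau \cite{GG24} reach the same distance deterministically in $\widetilde O(\log n)$ rounds of \LOCAL. This paper is about the range in between, where $\beta$ is a constant.

\subsection{Ruling Sets with Constant Distance}

Kothapalli and Pemmaraju \cite{KP12} computed $2$-ruling sets of general graphs in sublogarithmic time, and Bisht, Kothapalli, and Pemmaraju \cite{BKP14} extended their method to larger $\beta$. With faster MIS algorithms \cite{BEPS16,Gha16}, the method takes $O(\beta\log^{1/\beta}\Delta)+\poly(\log\log n)$ rounds of \LOCAL. For versions with small messages, see \cite{PPPRR17,Gha19}. The lower bound of Balliu, Brandt, Kuhn, and Olivetti \cite{BBKO22} is exponentially smaller. For constant $\beta$ it is $\Omega(\log\log n/\log\log\log n)$, and it holds on trees.

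Algorithms with $\poly(\log\log n)$ rounds have been found for several graph families. Kothapalli and Pemmaraju \cite{KP12} gave one for $3$-ruling sets in graphs of bounded arboricity. Baumecker, Maus, and Uitto \cite{BMU25} obtained $\beta=2$ for trees and high-girth graphs, and Baumecker, Latypov, Maus, and Uitto \cite{BLMU26} did so for bounded arboricity. Flin, Ghaffari, Halld\'orsson, Maus, and Nolin \cite[Lemma 2.1]{FGHMN26} obtained $\beta=2$ in graphs of bounded local independence. For general graphs, we know of no published algorithm with $\log^{o(1)} n$ rounds for any constant $\beta$, in either model.

\subsection{Our Contribution}

We close the exponential gap for every constant $\beta\ge5$, and we do so in \CONGEST.

\begin{restatable}{theorem}{ThmRuling}\label{thm:ruling}
There is a randomized algorithm that, with high probability, computes a $5$-ruling set of any $n$-node graph in $O(\log^6\log n)$ rounds of the \CONGEST model.
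\end{restatable}

Together with \cite{BBKO22}, this shows that the randomized \CONGEST complexity of $\beta$-ruling sets is $(\log\log n)^{\Theta(1)}$ for every constant $\beta\ge5$. The exponent $6$ comes from a single call to a known MIS algorithm on a graph of polylogarithmic degree. Everything else takes $O(\log\log\Delta)$ rounds. We do not determine the best exponent, and we do not claim that $5$ is the smallest possible distance.

\paragraph{Sparsification} The graph of polylogarithmic degree is produced by the following theorem.

\begin{restatable}{theorem}{ThmSparse}\label{thm:sparse}
There is a randomized \CONGEST algorithm that runs in $O(\log\log\Delta)$ rounds and, with high probability, computes a set $S$ of nodes such that $G[S]$ has maximum degree $O(\log^{40} n)$ and every node is within distance $5$ of $S$.
\end{restatable}

The algorithm of \cite{GV07} reaches polylogarithmic degree in the same number of rounds, but its distance is $O(\log\log\Delta)$. We have not tried to optimize the exponent $40$.

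\subsection{Our Techniques}

Our algorithm resembles the two-step scheme that Dory, Ghaffari, and Ilchi \cite{DGI22} used for dominating sets. Their first step builds a cheap partial solution, and it stops in a way that certifies something about each node left undominated. In the unweighted case, the certificates imply that no node has many undominated neighbors. Their randomized second step is a sampling loop that relies on this bound. The structure behind their analysis, a low out-degree orientation, is never computed. We use none of their theorems, but a similar pattern occurs twice in our algorithm. Both times, the partial solution is a random sample that is sparse enough to keep. The certificate is that a node missed by the sample has few candidates nearby.

The first occurrence, in Section~\ref{sec:large}, keeps the distance from growing. Subsampling a set of candidates takes roughly the square root of its degree, at the price of one more hop. We win this hop back. The certificate bounds the number of candidates within distance $4$ of each remaining node. After subsampling, we can therefore group these nodes into clusters so that each node borders few clusters. Each cluster then selects new candidates at pairwise distance at least $3$. This restores the old distance, and a cluster contributes at most one neighbor to any node. However, a leader has to learn its whole cluster, which needs large messages.

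The second occurrence, in Section~\ref{sec:small}, provides the bandwidth. A sparse sample covers every node whose $2$-hop neighborhood is larger than $\Delta$. Each remaining node of degree close to $\Delta$ is thus adjacent to a large part of its $2$-hop neighborhood. We show that almost every edge between such nodes then has many disjoint detours of length three. If we sample these nodes down to degree $f$, a small power of $\Delta$, almost every surviving edge can carry $f^7$ words in three rounds. As with the orientation in \cite{DGI22}, the detours appear only in the analysis. The nodes simply forward words along random edges.

\paragraph{Comparison to earlier techniques} Lowering the degree by sampling, and deferring the MIS computation to the end, comes from \cite{GV07,KP12}. Adding locally chosen nodes to reduce the distance of a ruling set was done in \cite{KMNW05,FGHMN26}. Those works assume that neighborhoods contain no large independent sets, which we do not. The number of clusters bordering a node is also a central quantity in \cite{GG24}. Dense regions have been used as a source of bandwidth in \CONGEST coloring, for example in \cite{HKMT21}. Our count of detours is the Cauchy--Schwarz argument familiar from the K\H{o}v\'ari--S\'os--Tur\'an theorem \cite{KST54}.

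\section{Preliminaries}

The input is a graph $G=(V,E)$ with $n$ nodes and maximum degree at most $\Delta$, where $4\le\Delta\le n$. We write $G[S]$ for the subgraph induced by $S$, and $N(v)$ for the set of neighbors of $v$ in the graph under discussion. A \emph{word} is a string of $O(\log n)$ bits.

An event holds \emph{with high probability} (w.h.p.) if it fails with probability at most $n^{-c}$, where the constant $c$ may be chosen freely. Throughout, $L=\lceil C\ln n\rceil$ for a constant $C$ that is large in terms of $c$. In particular, we may assume that $L$ exceeds any given absolute constant.

\begin{lemma}\label{lem:sample}
Sample each element of a set $A$ independently with probability $q$, and let $\mu=q|A|$. With probability at least $1-2e^{-L/8}$, at most $2\max\{\mu,L\}$ elements are sampled, and if $\mu\ge L$, at least $\mu/2$ elements are sampled.
\end{lemma}

\begin{proof}
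Let $Z$ be the number of sampled elements. Chernoff bounds give $\Pr[Z\ge 2m]\le e^{-m/3}$ for every $m\ge\mu$, and $\Pr[Z\le\mu/2]\le e^{-\mu/8}$.
\end{proof}

We apply Lemma~\ref{lem:sample} polynomially many times, always to a set that is fixed before the relevant coins are tossed. By a union bound, w.h.p.\ all these applications succeed, and we assume from now on that they do. The only other result we use is the following.

\begin{theorem}[Ghaffari, Grunau, and Rozho\v{n} \cite{GGR21}]\label{thm:mis}
In a graph with $n$ nodes and maximum degree at most $\Delta'$, an MIS can be computed w.h.p.\ in $O(\log\Delta'\cdot\log\log n+\log^6\log n)$ rounds of the \CONGEST model.
\end{theorem}

\paragraph{Model} The graph $G$ is also the communication network, and computation proceeds in synchronous rounds. In the \CONGEST model, a node may send $O(1)$ words to each neighbor per round, and different neighbors may get different words. Nodes have distinct one-word identifiers and private random bits, and they know $n$ and $\Delta$. When the algorithm ends, each node must know whether it belongs to the output.

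\section{Algorithm with Large Messages}\label{sec:large}

We first allow messages whose length is polynomial in the degree. In Section~\ref{sec:small} we run the resulting algorithm on sampled subgraphs of $G$.

\begin{lemma}\label{lem:large}
Let $F$ be a graph with at most $n$ nodes and maximum degree at most $f$, where $f\ge4$. There is an algorithm on $F$ that takes $O(\log\log f)$ rounds, uses messages of $O(f^6)$ words, and w.h.p.\ outputs sets $Y$ and $R$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $F[Y]$ has maximum degree at most $2L$, and $F[Y\cup R]$ has maximum degree at most $50L^8$.
\item Every node is within distance $3$ of $Y\cup R$, or has at least $L^4$ nodes of $Y$ within distance $4$.
\end{enumerate}
\end{lemma}

\begin{proof}
All distances in this proof are measured in $F$. We maintain a partial solution $Y$, which only grows, a set $X$ of candidates, and a number $D$. A node is \emph{active} if it has no node of $Y$ within distance $3$ and fewer than $L^4$ nodes of $Y$ within distance $4$. Between iterations, the following invariants hold.
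\begin{enumerate}[label=(\roman*)]
\item Every active node is within distance $2$ of $X$.
\item $F[X]$ has maximum degree at most $D$.
\item $F[Y]$ has maximum degree at most $2L$, and no node of $X$ is in $Y$ or adjacent to $Y$.
\end{enumerate}
Initially $Y=\emptyset$, $X=V(F)$, and $D=25L^8f$, so the invariants hold.

\paragraph{One iteration} The nodes perform the following steps.
\begin{enumerate}
\item Each node of $X$ joins $Y$ with probability $L/D$.
\item Each node of $X$ joins a fresh set $Z$ with probability $L/\sqrt D$. An active node is \emph{high} if some node of $Z$ is within distance $3$, and it picks one such node as its leader. Every other active node is \emph{low}, and it picks a node of $X$ within distance $2$ as its leader. The nodes with the same leader form a \emph{cluster}.
\item Each leader selects a maximal subset of its cluster whose nodes are at pairwise distance at least $3$. Let $\Xh$ be the set of selected high nodes, and $\Xl$ the set of selected low nodes.
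\item Each node of $\Xl$ joins $Y$ with probability $L/\sqrt D$.
\item The new $X$ consists of the nodes of $\Xh\cup\Xl$ that are neither in $Y$ nor adjacent to $Y$. The new value of $D$ is $5L^4\sqrt D$.
\end{enumerate}
In Steps 2 and 3, being active refers to the set $Y$ after Step 1. A low node can find a leader by invariant (i). We will have $D\ge25L^8$ throughout, so all probabilities are at most $1$.

\begin{claim}\label{clm:nbrs}
After Step 3, every active node has at most $4L^4\sqrt D$ neighbors in $\Xh$, and every low node has fewer than $\sqrt D$ neighbors in $\Xl$.
\end{claim}

\begin{proof}
Suppose a node has at least $2L^3D$ nodes of $X$ within distance $4$. Then at least $L^4$ of them join $Y$ in Step 1, and the node is no longer active. So an active node has fewer than $2L^3D$ nodes of $X$ within distance $4$. By Lemma~\ref{lem:sample}, at most $4L^4\sqrt D$ of them join $Z$. Similarly, a low node has fewer than $\sqrt D$ nodes of $X$ within distance $3$, because otherwise one of them would have joined $Z$.

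Two nodes selected from the same cluster have no common neighbor. Hence the selected neighbors of a node $v$ have distinct leaders. If such a neighbor is high, its leader is a node of $Z$ within distance $4$ of $v$. If it is low, its leader is a node of $X$ within distance $3$ of $v$. The two counts above give the claim.
\end{proof}

\begin{claim}\label{clm:inv}
An iteration preserves invariants (i)--(iii).
\end{claim}

\begin{proof}
For (i), let $v$ be active at the end of the iteration. Then $v$ was active in Step 2, so it belongs to a cluster. By maximality, some selected node $x$ is within distance $2$ of $v$. If $x$ were in $Y$ or adjacent to $Y$, then $v$ would be within distance $3$ of $Y$. So $x$ belongs to the new $X$.

For (ii), let $x$ belong to the new $X$. It was active in Step 3, so it has at most $4L^4\sqrt D$ neighbors in $\Xh$. It has fewer than $\sqrt D$ neighbors in $\Xl$, because otherwise one of them would have joined $Y$ in Step 4. Its degree in the new $X$ is thus at most $5L^4\sqrt D$.

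For (iii), the iteration adds two batches of nodes to $Y$. The batch of Step 1 is a sample of $X$. It has no edge to the earlier part of $Y$ by (iii), and it induces degree at most $2L$ by (ii) and Lemma~\ref{lem:sample}. The batch of Step 4 consists of nodes that were active after Step 1, so it also has no edge to the earlier part of $Y$. It induces degree at most $2L$ by Claim~\ref{clm:nbrs} and Lemma~\ref{lem:sample}. Step 5 enforces the second half of (iii).
\end{proof}

An iteration replaces the ratio $D/(25L^8)$ by its square root. This ratio starts at $f$, so after $\lceil\log_2\log_2 f\rceil$ iterations we have $D\le50L^8$. We then stop and output $Y$ and $R=X$. Property (a) follows from (ii) and (iii). Property (b) holds for active nodes by (i), and for all other nodes by definition.

It remains to implement an iteration. To determine its status and leader, a node needs only the members of $X$, $Y$, and $Z$ within distance $4$. A leader needs only the adjacency lists of the nodes in its cluster, which are within distance $3$. It then announces the selected nodes up to distance $3$. So an iteration consists of $O(1)$ floods to distance at most $4$, in each of which a node originates $O(f^3)$ words. In such a flood, a node forwards only words that originated within distance $3$ of it. Each message therefore has $O(f^6)$ words.
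\end{proof}

\section{Algorithm with Small Messages}\label{sec:small}

We now work in the \CONGEST model. We first prove Theorem~\ref{thm:sparse}, and then turn its output into a ruling set.

\subsection{Sparsification}

The algorithm runs in phases, each of which lowers the maximum degree polynomially. A phase sets aside two sparse sets $A$ and $B$, and a denser set $Q$ of \emph{hubs}. Almost all edges between hubs come with enough bandwidth for Lemma~\ref{lem:large}.

\begin{lemma}\label{lem:phase}
Let $g\ge L$ be an integer with $g^{40}=O(n)$, and let $f=2Lg$. Let $H$ be an induced subgraph of $G$ with maximum degree at most $g^{40}$. In $O(1)$ rounds of \CONGEST on $H$, w.h.p., we can compute disjoint node sets $A,B,Q,W$ and a spanning subgraph $F$ of $H[Q]$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $H[W]$ has maximum degree at most $2g^{39}$. Every node of $H$ outside $W$ is within distance $3$ of $A\cup B$ or within distance $1$ of $Q$.
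\item No edge joins two different sets among $A,B,Q,W$. Both $H[A]$ and $H[B]$ have maximum degree at most $2L$.
\item $F$ has maximum degree at most $f$, and each node of $Q$ is incident to at most $2L$ edges of $H[Q]$ that are not in $F$.
\item One round on $F$ with messages of $f^7$ words can be simulated in three rounds of \CONGEST, using only edges of $H$ with both endpoints outside $W$.
\end{enumerate}
\end{lemma}

\ThmSparse*

\begin{proof}
Start with $H=G$ and $g=\lceil\Delta^{1/40}\rceil$. While $g\ge L$, apply Lemma~\ref{lem:phase}, then replace $H$ by $H[W]$ and $g$ by $\lceil g^{0.99}\rceil$. The degree bound of the lemma is maintained because $2g^{39}\le g^{39.6}$. There are $O(\log\log\Delta)$ phases, and each takes $O(1)$ rounds. Let $W^*$ be the node set of the final graph $H$. It induces maximum degree at most $L^{40}$.

Next, we run Lemma~\ref{lem:large} on the graph $F$ of every phase. Its messages have $O(f^6)$ words, which is at most $f^7$ since $f\ge L$. So property (d) applies. The simulation for a phase uses only edges between nodes that leave $H$ in that phase. Different phases therefore use disjoint edges, and all simulations can run at once. This takes $O(\log\log\Delta)$ rounds.

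Let $S$ be the union of $W^*$ and the sets $A$, $B$, and $Y\cup R$ of all phases. By (b), no edge joins two of these parts. Each set $A$ or $B$ induces degree at most $2L$. By (c) and Lemma~\ref{lem:large}(a), each set $Y\cup R$ induces degree at most $50L^8+2L$ in $G$. Hence $G[S]$ has maximum degree at most $L^{40}$.

A node outside $W^*$ leaves $H$ in some phase. By (a), it is within distance $3$ of $A\cup B$ or within distance $1$ of a hub. Since $F$ is a subgraph of $G$, Lemma~\ref{lem:large}(b) places every hub within distance $4$ of $S$. So every node is within distance $5$ of $S$.
\end{proof}

The same argument gives a little more, which we use in Section~\ref{sec:ruling}.

\begin{observation}\label{obs:extra}
Let $Y^*\subseteq S$ be the union of the sets $Y$ of all phases. Then $G[Y^*]$ has maximum degree at most $4L$. Every node is within distance $4$ of $S$, or has at least $L^4$ nodes of $Y^*$ within distance $5$.
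\end{observation}

\begin{proof}
A node of $Y^*$ has at most $2L$ neighbors in $Y^*$ along edges of $F$, and at most $2L$ along other edges. For the second statement, add one hop to each alternative of Lemma~\ref{lem:large}(b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:phase}]
All neighborhoods, degrees, and distances in this proof refer to $H$. Let $d=g^{39}$, and call a node \emph{light} if its degree is less than $d$.

\paragraph{Choosing the sets} The nodes perform the following steps.
\begin{enumerate}
\item Each node joins $A$ with probability $L/g^{40}$. Let $V_1$ be the set of nodes at distance at least $3$ from $A$.
\item Each light node of $V_1$ joins $B$ with probability $L/d$. Let $V_2$ be the set of nodes of $V_1$ that are not light and have no neighbor in $B$.
\item Each node of $V_2$ joins $Q$ with probability $L/d$.
\item Let $W$ be the set of nodes at distance at least $4$ from $A$, at least $3$ from $B$, and at least $2$ from $Q$.
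\end{enumerate}

By construction, the four sets are disjoint and no edge joins two of them. By Lemma~\ref{lem:sample}, every node has at most $2L$ neighbors in $A$, and every light node has at most $2L$ neighbors in $B$. This proves (b).

For (a), let $v\in W$. All neighbors of $v$ lie in $V_1$, and none of them is adjacent to $B$. So each neighbor is a light node of $V_1$ or a node of $V_2$. There are fewer than $d$ of each kind, because otherwise $v$ would have a neighbor in $B$ or in $Q$. Hence $v$ has degree less than $2d$. The second half of (a) follows from the definition of $W$.

We record two more consequences of Lemma~\ref{lem:sample}. Every node has at most $2Lg=f$ neighbors in $Q$. Every node of $V_1$ has fewer than $g^{40}$ nodes within distance $2$, because otherwise one of them would have joined $A$.

\paragraph{Few edges are thin} Consider an edge $uw$ with $u,w\in V_2$. A \emph{detour} of $uw$ is an ordered pair $(x,y)$ of adjacent nodes with $x\in N(u)$ and $y\in N(w)$. Two detours are \emph{disjoint} if they differ in both entries. Let $P=f^{17}L$. The edge $uw$ is \emph{thick} if it has $P$ pairwise disjoint detours, and \emph{thin} otherwise. Reversing the pairs shows that this does not depend on the order of $u$ and $w$. The algorithm does not compute which edges are thick.

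\begin{claim}\label{clm:thin}
Every node $u\in V_2$ is incident to at most $d$ thin edges.
\end{claim}

\begin{proof}
Let $T\subseteq V_2$ be the set of nodes joined to $u$ by a thin edge. For $w\in T$, take a maximal family of pairwise disjoint detours of $uw$. It has fewer than $P$ members, and every detour shares its first or its second entry with one of them. So $uw$ has at most $2Pg^{40}$ detours. Every choice of $x\in T$ and $y\in N(x)\cap N(w)$ gives a detour of $uw$. Summing over $w\in T$, we get
\[
\sum_{y}|N(y)\cap T|^2
=\sum_{w\in T}\sum_{x\in T}|N(x)\cap N(w)|
\le 2Pg^{40}\,|T|.
\]
Only nodes $y$ within distance $2$ of $u$ contribute to the left side, and there are fewer than $g^{40}$ of them. Also, $\sum_y|N(y)\cap T|\ge d|T|$ because no node of $T$ is light. By the Cauchy--Schwarz inequality, the left side is at least $d^2|T|^2/g^{40}$. Using $L\le g$ and $f\le2g^2$, we conclude that
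\[
|T|\le \frac{2Pg^{80}}{d^2}=2f^{17}Lg^2\le2^{18}g^{37}\le d .\qedhere
\]
\end{proof}

The thin edges are determined before Step 3. By Claim~\ref{clm:thin} and Lemma~\ref{lem:sample}, each node of $Q$ therefore has at most $2L$ thin edges to other nodes of $Q$. It remains to construct a graph $F$ that satisfies (d) and contains all thick edges of $H[Q]$.

\paragraph{Routing} Let $M=f^7$, and let $Q^+$ be the set of nodes within distance $1$ of $Q$. A \emph{slot} is a triple $(u,w,j)$, where $u$ and $w$ are adjacent hubs and $1\le j\le M$. It stands for the $j$-th word of the message from $u$ to $w$, and its name fits in $O(1)$ words. In $O(1)$ rounds, each node learns which of its neighbors are in $Q$ and which are in $Q^+$. The nodes then make the following independent, uniformly random choices, once and for all. A choice with no options is skipped.
\begin{itemize}
\item For each neighbor $x$, a hub $u$ chooses a slot $\mathrm{out}(u,x)$ with first entry $u$.
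\item For each neighbor $y\in Q^+$, a node $x\in Q^+$ chooses a hub $\mathrm{via}(x,y)\in N(x)\cap Q$.
\item For each neighbor $y$, a hub $w$ chooses a slot $\mathrm{in}(w,y)$ with second entry $w$, and tells it to $y$.
\end{itemize}
One round of communication between hubs is simulated as follows.
\begin{enumerate}
\item Each hub $u$ sends to each neighbor $x$ the name and the content of the slot $\mathrm{out}(u,x)$.
\item Each $x\in Q^+$ sends to each neighbor $y\in Q^+$ what it received from $\mathrm{via}(x,y)$.
\item Each $y\in Q^+$ sends to each adjacent hub $w$ the content of the slot $\mathrm{in}(w,y)$, if it received this slot in the second round.
\end{enumerate}
In each round, an edge carries $O(1)$ words per direction. Only edges inside $Q^+$ are used, and $Q^+$ is disjoint from $W$.

Whether a slot is delivered depends only on the random choices, not on the contents. The hubs therefore make one test run. Afterwards, each hub $w$ tells each adjacent hub $u$ whether all $M$ slots from $u$ to $w$ arrived. Let $F$ consist of the edges of $H[Q]$ for which all slots arrived in both directions. Both endpoints know whether an edge is in $F$, and (d) holds.

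\begin{claim}\label{clm:route}
W.h.p., every thick edge of $H[Q]$ belongs to $F$.
\end{claim}

\begin{proof}
Fix a slot $s=(u,w,j)$ such that $uw$ is thick, and let $(x,y)$ be a detour of $uw$. Both $x$ and $y$ lie in $Q^+$. The slot is delivered if
\[
\mathrm{out}(u,x)=s,\qquad \mathrm{via}(x,y)=u,\qquad \mathrm{in}(w,y)=s .
\]
Every node has at most $f$ neighbors in $Q$, so this has probability at least $\frac1{fM}\cdot\frac1f\cdot\frac1{fM}=f^{-17}$. Disjoint detours involve different random choices, so their events are independent. Hence $s$ is lost with probability at most $(1-f^{-17})^P\le e^{-L}$. Since $M\le g^{40}=O(n)$, there are $O(n^3)$ slots, and a union bound proves the claim.
\end{proof}

Thus every edge of $H[Q]$ that is missing from $F$ is thin, which gives (c). All steps above take $O(1)$ rounds.
\end{proof}

\subsection{From Sparsification to a Ruling Set}\label{sec:ruling}

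Any MIS of $G[S]$ is a $6$-ruling set of $G$. To save one hop, we begin the MIS computation with one marking step in the style of Luby \cite{Lub86}.

\ThmRuling*

\begin{proof}
Compute $S$ by Theorem~\ref{thm:sparse}, and let $Y^*$ be as in Observation~\ref{obs:extra}. Mark each node of $Y^*$ independently with probability $1/(8L)$. Let $I_0$ be the set of marked nodes that have no marked neighbor. Use Theorem~\ref{thm:mis} to compute an MIS $I_1$ of the subgraph induced by the nodes of $S$ that are neither in $I_0$ nor adjacent to $I_0$. Then $I=I_0\cup I_1$ is an MIS of $G[S]$. Since $G[S]$ has polylogarithmic degree, the total running time is $O(\log^6\log n)$.

A node within distance $4$ of $S$ is within distance $5$ of $I$. By Observation~\ref{obs:extra}, any other node $v$ has at least $L^4$ nodes of $Y^*$ within distance $5$. A ball of radius $2$ in $G[Y^*]$ has at most $16L^2+1$ nodes. So among these $L^4$ nodes we can greedily find at least $L^2/17$ whose closed neighborhoods in $G[Y^*]$ are pairwise disjoint. Each of them joins $I_0$ with probability at least
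\[
\frac1{8L}\left(1-\frac{4L}{8L}\right)=\frac1{16L},
\]
and these events are independent. The probability that none of them joins is at most $e^{-L/272}$. By a union bound over $v$, w.h.p.\ every node is within distance $5$ of $I$.
\end{proof}

\begin{remark}[Unknown $\Delta$]
The nodes may use $n$ in place of $\Delta$. Theorem~\ref{thm:sparse} then takes $O(\log\log n)$ rounds, and Theorem~\ref{thm:ruling} is unchanged.
\end{remark}

\begin{remark}[Local computation]
Apart from the call to Theorem~\ref{thm:mis}, the only nontrivial local computation is the selection by the leaders in Lemma~\ref{lem:large}. It can be done greedily in polynomial time.
\end{remark}

\end{document}
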